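\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,microtype}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{technical}{Technical lemma}
\renewcommand{\thetechnical}{\Alph{technical}}
\newtheorem*{known}{Theorem}
\newtheorem*{property}{Property}
\newtheorem*{definition}{Definition}
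\newtheorem*{remark}{Remark}

\begin{document}

\title[Twistor spaces of Dirac structures]{Twistor spaces of Dirac structures and the topology of compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use twistor spaces made of complex Dirac structures to prove that the rational cohomology of compact complex manifolds is unrestricted in low degrees. For every finite connected CW complex $K$ and every integer $k$, we construct a compact complex manifold with a map to $K$ that is an isomorphism on rational homology up to degree $k$. We also construct one whose map to $K$ is an isomorphism on fundamental groups and splits rationally. In particular, every simply connected finite complex is a rational homotopy retract of a simply connected compact complex manifold. These results extend Taubes's theorem on fundamental groups to all degrees, at the price of a large dimension. The last section transfers the second result to generalized complex structures with type change.
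\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Generalized complex geometry, founded by Hitchin \cite{Hit} and Gualtieri \cite{Gua}, contains complex and symplectic geometry as its two extreme cases. One of its basic problems is to decide what topology a compact manifold with such a structure can have. In real dimension four the two extreme cases are strongly restricted, and Cavalcanti and Wensink \cite{CW} have recently found restrictions on stable structures as well. In higher dimensions the problem is wide open, already for complex manifolds. The Kähler condition forces even odd-degree Betti numbers and formality \cite{DGMS}. One would like to know whether any constraint of this kind follows from the complex structure alone.

The best evidence that none does comes from twistor theory. Atiyah, Hitchin and Singer \cite{AHS} attach a complex threefold to every anti-self-dual four-manifold, and Taubes \cite{Tau} deduced that every finitely presented group is the fundamental group of a compact complex threefold. Davidov and Mushkarov \cite{DM} and Deschamps \cite{Des} built twistor spaces out of generalized complex structures. These are integrable only under severe curvature conditions, which leave little freedom in the topology.

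In this article we pass from the fundamental group to all degrees. We enlarge the twistor fibre to the compact manifold of complex Dirac structures, and we replace the Riemannian base by a hyperbolic group. We then show that the group can be chosen to imitate any finite complex $K$. This gives two results.
\begin{enumerate}
\item[a)] For every $k$, some compact complex manifold maps to $K$ by an isomorphism on rational homology in degrees at most $k$ (Theorem \ref{t1}).
\item[b)] Some compact complex manifold maps to $K$ by an isomorphism on fundamental groups, and has $K$ as a rational retract (Theorem \ref{t2}).
\end{enumerate}
Every configuration of rational cup products and Massey products therefore occurs on a compact complex manifold. When $K$ is simply connected, so is the manifold in b). The final section gives the analogue of b) for generalized complex structures whose type jumps.

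These theorems do not decide whether a given manifold carries a complex or generalized complex structure. The coefficients are rational, the dimension of our manifolds is large and not controlled, and we do not obtain a) and b) on the same manifold.

\section{Preliminaries}

\subsection{Generalized complex structures and Dirac structures}
For a vector space $U$, the sum $U\oplus U^*$ carries the symmetric form
\[
\langle x+\xi,\,y+\eta\rangle=\tfrac12\big(\xi(y)+\eta(x)\big).
\]

\begin{definition}[\cite{Gua}]
Let $U$ be real. A \emph{complex Dirac structure} on $U$ is a maximal isotropic subspace $E$ of $(U\oplus U^*)\otimes\C$. It is a \emph{generalized complex structure} if $E\cap\overline E=0$, and its \emph{type} is the codimension of its projection to $U\otimes\C$. On a manifold one takes $U$ to be the tangent bundle and requires $E$ to be closed under the Courant bracket.
\end{definition}

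Every nondegenerate complex quadratic space $\WW$ of dimension $2r$ is isomorphic to $(U\oplus U^*)\otimes\C$ for some $U$. Its maximal isotropic subspaces form two families. We fix one, $\F\cong SO(2r)/U(r)$, and let $E$ also denote its tautological bundle. The following facts are classical.

\begin{property}
The manifold $\F$ is compact, complex and simply connected, with tangent bundle $\Lambda^2E^*$.
\begin{enumerate}
\item[a)] The subspaces containing a given isotropic line form a submanifold of codimension $r-1$.
\item[b)] We have $\ch_j(E)=0$ for even $j>0$. In degrees less than $2r$, the algebra $H^*(\F;\Q)$ is polynomial on the classes $\ch_j(E)$ with $j$ odd.
\end{enumerate}
\end{property}

Dimensions and codimensions of complex spaces are complex. We shall often use that the complement of a closed analytic subset of codimension at least $c$ in a complex manifold has $(2c-1)$-connected inclusion.

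\subsection{Classical twistor spaces}
The twistor space of an oriented Riemannian four-manifold is the bundle of orthogonal almost complex structures inducing the orientation. It is a complex manifold exactly when the metric is anti-self-dual \cite{AHS}.

\begin{known}[\cite{Tau}]
Every finitely presented group is the fundamental group of a compact complex threefold.
\end{known}

Panov and Petrunin \cite{PP} gave another proof, by resolving twistor spaces of hyperbolic orbifolds. Our construction is modelled on theirs.

\subsection{Anosov representations}
Write $\sigma_1\geq\sigma_2\geq\cdots$ for the singular values of a matrix, and $|\gamma|$ for the word length in a finitely generated group $\Gamma$.

\begin{definition}
A representation $\rho:\Gamma\to GL(n,\C)$ is \emph{projective Anosov} if there are $A,\varepsilon>0$ such that
\[
\sigma_1(\rho(\gamma))\geq Ae^{\varepsilon|\gamma|}\,\sigma_2(\rho(\gamma))\qquad\text{for all }\gamma\in\Gamma .
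\]
\end{definition}

By \cite{KLP,BPS} this is equivalent to the definition used in \cite{GW}. The group is then hyperbolic and there is a continuous equivariant \emph{limit map} $\xi:\partial\Gamma\to\PP^{n-1}$. It sends the attracting point of each element of infinite order to its attracting eigenline. We need the two theorems below. The first relies on the work of Agol and of Haglund and Wise on cube complexes.

\begin{known}[Douba--Fléchelles--Weisman--Zhu \cite{DFWZ}]
A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex has a projective Anosov representation into some $SL(d,\R)$.
\end{known}

\begin{known}[Guichard--Wienhard {\cite[\S8]{GW}}]
Let $\Gamma$ be a non-elementary hyperbolic group and let $\rho:\Gamma\to SO(\WW)$ be projective Anosov, with $\dim\WW=2r\geq6$. The lines $\xi(x)$ are isotropic, the set
\[
\Omega=\{E\in\F:\ \xi(x)\not\subset E\text{ for all }x\in\partial\Gamma\}
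\]
is open, and $\Gamma$ acts on it properly discontinuously with compact quotient.
\end{known}

\section{The twistor space of a hyperbolic group}

\subsection{Construction}
Call a group $\Gamma$ \emph{admissible} if it is non-elementary hyperbolic, acts properly and cocompactly on a CAT(0) cube complex, and has a homomorphism $\nu$ to a finite group $Q$ that is injective on every finite subgroup.

For such a group, choose a projective Anosov representation $\rho_0:\Gamma\to SL(d,\R)$. Let $\Gamma$ act by conjugation on $W=\End(\C^d)$, preserving the form $b(A,B)=\tr(AB)$. Choose an integer $a\geq d^2$. Let $R$ be the sum of $a$ copies of the complex regular representation of $Q$, on which $\Gamma$ acts through $\nu$. Form the orthogonal sum
\[
\WW=W\oplus(R\oplus R^*)\oplus\C^e .
\]
The action on $\C^e$ is trivial, and $e\leq3$ is chosen so that $\dim\WW=2r$ with $r$ odd. We obtain a representation $\rho:\Gamma\to SO(\WW)$ that is injective on finite subgroups.

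\begin{proposition}\label{p1}
The representation $\rho$ is projective Anosov, and all its limit lines lie in $W$.
\end{proposition}

\begin{proof}
Let $\sigma_1,\dots,\sigma_d$ be the singular values of $\rho_0(\gamma)$. Those of $\rho(\gamma)$ are the quotients $\sigma_i/\sigma_j$, together with further values equal to $1$. The ratio of the two largest is $\min(\sigma_1/\sigma_2,\ \sigma_{d-1}/\sigma_d)$. The second term is the gap of $\rho_0(\gamma^{-1})$, so both terms grow exponentially with $|\gamma|$. Attracting eigenlines lie in $W$, because $\Gamma$ acts on $W^\perp$ through a finite group. Attracting points are dense in $\partial\Gamma$, which gives the last assertion.
\end{proof}

\begin{definition}
The \emph{twistor space} of $\Gamma$, for these choices, is the compact complex orbifold $\ZZ(\Gamma)=\Omega/\Gamma$.
\end{definition}

\subsection{Comparison with earlier constructions}
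For a lattice of $SO(4,1)$ acting on $\C^5$, the maximal isotropic subspaces form $\PP^3$. The corresponding domain consists of two copies of the classical twistor space of hyperbolic four-space. In this sense $\ZZ(\Gamma)$ generalizes the twistor space of a manifold of constant negative curvature.

The fibre used in \cite{DM} is the set of all linear generalized complex structures, a non-compact open set of Dirac structures. Deschamps \cite{Des} makes it compact by imposing compatibility with a metric, and this is the source of his curvature conditions. We compactify it by allowing all Dirac structures, and remove those that contain a limit line.

Compact complex manifolds $\Omega/\Gamma$ go back to \cite{GW}, and their geometry was studied by Dumas and Sanders \cite{DS}. The new ingredients here are the choice of $\Gamma$ and the removal of the cohomology of $\F$.

Some universality results beyond the fundamental group were already known. Bosio and Meersseman \cite{BM} obtain arbitrary torsion in the homology of compact complex manifolds. Fine and Panov \cite{FP} show that every closed oriented manifold of even dimension is dominated by a symplectic one. Gao, Tang and Yan \cite{GTY1,GTY2} construct complex structures on certain products with $S^4$, so that $S^4$ is a retract of a compact complex manifold. We know of no earlier result of the form of Theorem \ref{t1} or \ref{t2} for general $K$.

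\subsection{Topology of the domain}

\begin{proposition}\label{p2}
Let $k$ be given. If $a$ is large enough, the inclusion $\Omega\subset\F$ is $(k+2)$-connected. In particular $\Omega$ is connected and simply connected.
\end{proposition}

\begin{proof}
Put $\Sigma=\{E\in\F:E\cap W\neq0\}$. The isotropic lines of $W$ depend on $d^2-2$ parameters. So $\Sigma$ is an algebraic subset of codimension at least $r-d^2+1$, and this tends to infinity with $a$. By Proposition \ref{p1} we have $\F\setminus\Sigma\subset\Omega$. Thus $\F\setminus\Sigma$ is the complement of an analytic subset of large codimension both in $\Omega$ and in $\F$, and both inclusions are highly connected.
\end{proof}

\subsection{Realization of cohomology}
We can now state the main theorem.

\begin{theorem}\label{t1}
Let $K$ be a finite connected CW complex and $k\geq 1$ an integer. There are a compact connected complex manifold $X$ and a continuous map $f:X\to K$ such that
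\[
f_*:H_j(X;f^*\LL)\longrightarrow H_j(K;\LL)
\]
is an isomorphism for every $j\leq k$ and every local system $\LL$ of $\Q$-vector spaces on $K$. Every sufficiently large dimension is possible for $X$.
\end{theorem}

In particular $f^*$ identifies the rational cohomology rings of $K$ and $X$ up to degree $k$. It is induced by a map of Sullivan algebras, so it respects Massey products. Every simply connected Sullivan algebra of finite type is realized in any range of degrees by a finite complex \cite{Sul}. This gives the following consequence.

\begin{corollary}
Every simply connected Sullivan algebra of finite type over $\Q$ is, up to any given degree, a model for a compact complex manifold. In particular, every finite-dimensional graded commutative $\Q$-algebra $A$ with $A^0=\Q$ and $A^1=0$ agrees, up to any given degree, with the cohomology of a compact complex manifold.
\end{corollary}

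\section{Proof}

\subsection{Technical lemma}
The proof of Theorem \ref{t1} rests on the following statement.

\begin{technical}\label{tA}
For every finite connected CW complex $K$ there is an admissible group $\Gamma$, acting properly and cocompactly on a CAT(0) cube complex $\wt Y$, such that $\wt Y/\Gamma$ is homotopy equivalent to $K$. The stabilizer of each cube fixes it pointwise.
\end{technical}

This belongs to the line of the theorems of Kan and Thurston \cite{KT} and Leary and Nucinkis \cite{LN}. Januszkiewicz and Świątkowski \cite{JS} proved the analogous statement for hyperbolic groups acting on simplicial complexes. We need cubes in order to apply \cite{DFWZ}. We follow their idea of using complexes of very large finite groups, and we take the finite groups from Otto \cite{Ott}.

Let $I=\{1,\dots,N\}$. An \emph{$I$-set} is a finite set with $N$ involutions $x_1,\dots,x_N$, possibly trivial, acting on the right. Let $Q$ be a finite group generated by involutions $x_1,\dots,x_N$. For $J\subset I$, write $Q_J$ for the subgroup generated by the $x_i$ with $i\in J$. A set $gQ_J$, together with its label $J$, is a \emph{$J$-coset}.

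\begin{definition}
A \emph{cycle of length $m$} in $Q_J$ is a family $(g_t,J_t)_{t\in\Z/m}$, with $g_t\in Q_J$ and $J_t\subset J$, such that $g_{t+1}\in C_t:=g_tQ_{J_t}$ and the cosets $D_t:=g_tQ_{J_{t-1}\cap J_t}$ satisfy $D_t\cap D_{t+1}=\emptyset$ for all $t$. We call $Q_J$ \emph{acyclic} if it has no cycle of length $2$, $3$ or $4$.
\end{definition}

The absence of cycles of length two means that
\begin{equation}\label{inter}
Q_{J_1}\cap Q_{J_2}=Q_{J_1\cap J_2}\qquad\text{for all }J_1,J_2\subset J .
\end{equation}

\begin{proposition}[Otto \cite{Ott}]\label{p3}
Given finitely many $I$-sets, there is an acyclic finite group $Q=Q_I$, with distinct generators $x_i$ of order two, that acts on each of them by the given involutions.
\end{proposition}

\begin{proof}
We give Otto's argument in the case needed. A \emph{chain} in a group consists of $J_t$-cosets $C_1,\dots,C_m$, with $1\leq m\leq4$, and of $(J_{t-1}\cap J_t)$-cosets $D_t\subset C_{t-1}\cap C_t$ for $2\leq t\leq m$, such that consecutive $D_t$ are disjoint.

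Its \emph{unfolding} is the disjoint union of the $C_t$, with the copies of $D_t$ in $C_{t-1}$ and in $C_t$ identified. Each point lies in one copy or in two consecutive copies. Let $x_i$ act on a point by right multiplication in a copy $C_t$ containing it with $i\in J_t$, and trivially if there is no such copy. When two copies qualify they give the same result, since $D_t$ is then stable under $x_i$. So the unfolding is an $I$-set.

Let $Q^0$ be the permutation group generated by the $x_i$ on the union of the given $I$-sets and of $\{\pm1\}^N$, where $x_i$ changes the $i$th sign. Let $Q^{l+1}$ be the permutation group they generate on the union of $Q^l$ and of the unfoldings of all chains in $Q^l$ whose labels satisfy $|J_t|\leq l$. There are surjections $Q^{l+1}\to Q^l$. We prove by induction that, for $|J|\leq l$,
\[
(\mathrm a_l)\quad Q^l_J\text{ is acyclic},\qquad\qquad
(\mathrm b_l)\quad Q^{l+1}_J\to Q^l_J\text{ is an isomorphism}.
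\]
Both statements are trivial for $l=0$.

\emph{$(\mathrm a_l)$ and $(\mathrm b_l)$ imply $(\mathrm a_{l+1})$.} Only the case $|J|=l+1$ needs proof. Suppose that $Q^{l+1}_J$ has a cycle of length $m\in\{2,3,4\}$. No $J_t$ equals $J$, since otherwise $D_t=C_{t-1}\supset D_{t-1}$. Hence $|J_t|\leq l$, and by $(\mathrm b_l)$ each $C_t$ maps injectively to $Q^l$. The images of $C_1,\dots,C_m$ and $D_2,\dots,D_m$ form a chain in $Q^l$, and $Q^{l+1}$ acts on its unfolding.

Put $h_t=g_t^{-1}g_{t+1}\in Q^{l+1}_{J_t}$. Applied in turn, $h_1,\dots,h_m$ carry the point $g_1$ of the first copy through $g_2,\dots,g_m$ to a point of the last copy. Since $g_1\notin D_2$, the initial point lies only in the first copy. So $h_1\cdots h_m$ acts nontrivially, although this product equals $1$. This is a contradiction.

\emph{$(\mathrm b_{l-1})$ and $(\mathrm a_l)$ imply $(\mathrm b_l)$.} Let $|J|\leq l$. Let $O$ be an orbit of the $x_i$, $i\in J$, in one of the unfoldings used to define $Q^{l+1}$. We must show that their action on $O$ factors through $Q^l_J$. If $O$ meets a copy $C_t$ with $J\subset J_t$, then $O$ is a $J$-coset of $Q^l$ and this is clear.

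Otherwise $J'_t=J\cap J_t$ has at most $l-1$ elements whenever $O$ meets $C_t$. By \eqref{inter} in the acyclic group $Q^l_{J_t}$, a $J'_t$-coset of $C_t$ meets $D_t$ in the empty set or in a single $(J'_{t-1}\cap J'_t)$-coset. It therefore meets at most one $J'_{t-1}$-coset of the preceding copy. In the same way it meets at most one $J'_{t+1}$-coset of the following copy. So $O$ contains at most one such coset in each copy, and it is the unfolding of a chain with labels $J'_t$. By $(\mathrm b_{l-1})$, this chain maps to a chain in $Q^{l-1}$ with an isomorphic unfolding. The group $Q^l$ acts on that unfolding by its definition. This proves $(\mathrm b_l)$.

The group $Q=Q^N$ has the required properties.
\end{proof}

The \emph{coset complex} of $Q$ has one simplex of dimension $|A|-1$ for each $(I\setminus A)$-coset, where $\emptyset\neq A\subset I$. The vertices of $gQ_{I\setminus A}$ are the cosets $gQ_{I\setminus\{i\}}$ with $i\in A$.

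\begin{corollary}\label{c2}
The coset complex of an acyclic group is a flag simplicial complex in which every cycle of four edges has a diagonal.
\end{corollary}

\begin{proof}
By \eqref{inter}, a nonempty intersection of cosets is a coset. Hence a simplex is determined by its vertices, and a set of vertices spans a simplex exactly when these cosets have a common element.

Let $C_1,\dots,C_m$ be cosets, with $m=3$ or $4$, such that cyclically consecutive ones meet. Choose $g_t\in C_{t-1}\cap C_t$. Then $D_t=C_{t-1}\cap C_t$, so by acyclicity three consecutive cosets have a common element. For $m=4$ this gives the diagonal. For $m=3$ it says that three pairwise intersecting cosets have a common element. Replacing two cosets by their intersection and using induction, the same holds for any finite family of pairwise intersecting cosets. This is the flag condition.
\end{proof}

\begin{proposition}\label{p4}
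The complex $K$ is homotopy equivalent to a finite union $Y$ of unit $N$-cubes of the standard tiling of $\R^N$, for some $N\geq2$, with the following property. For each face $c$ of $Y$, any two $N$-cubes of $Y$ containing $c$ are joined by a sequence of $N$-cubes of $Y$ containing $c$, in which consecutive cubes share a facet.
\end{proposition}

\begin{proof}
We may assume that $K$ is a simplicial complex with vertex set $I$, where $N\geq 2$. Radial projection identifies it with
\[
K_0=\{x\in[0,1]^N:\ \max_i x_i=1\text{ and the support of $x$ is a simplex of }K\},
\]
which is a union of faces of the cube. Define $p:[0,3]^N\to[0,1]^N$ in each coordinate by $t\mapsto\min(1,\max(0,t-1))$, and put $Y=p^{-1}(K_0)$. This is the union of the unit $N$-cubes $C$ with $p(C)\subset K_0$. It deformation retracts linearly onto $K_0+(1,\dots,1)$.

An $N$-cube of $[0,3]^N$ containing $c$ is specified by choosing the middle interval or the outer interval in each coordinate where $c$ has the constant value $1$ or $2$. Changing a choice from middle to outer replaces $p(C)$ by one of its faces, so the cube stays in $Y$. Every $N$-cube of $Y$ containing $c$ is thus joined to the one for which all choices are outer.
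\end{proof}

\begin{proof}[Proof of Technical lemma \ref{tA}]
Let $\CC$ be the set of $N$-cubes of $Y$. For $i\in I$ and $\epsilon\in\{0,1\}$, each cube has exactly one facet on which the $i$th coordinate is constant and congruent to $\epsilon$ modulo $2$. Define an involution $s_i^\epsilon$ of $\CC$ by sending a cube to its neighbour across that facet if the neighbour lies in $Y$, and fixing it otherwise. Each vertex $(\epsilon_1,\dots,\epsilon_N)$ of $\square=[0,1]^N$ makes $\CC$ an $I$-set, with $x_i$ acting as $s_i^{\epsilon_i}$. Let $Q$ be the group given by Proposition \ref{p3} for these $2^N$ structures.

To a face $c$ of $\square$, whose set of constant coordinates is $J$, assign the group $G_c=Q_J$. With the inclusions, these form a simple complex of finite groups over $\square$. Let $G$ be its direct limit. The inclusions $Q_J\subset Q$ define a homomorphism $\nu:G\to Q$ that is injective on every $G_c$. We can therefore form the development
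\[
\wt Y=(G\times\square)/\sim,\qquad (g,x)\sim(gh,x)\quad\text{for }h\in G_{c(x)},
\]
where $c(x)$ is the smallest face containing $x$. It is a simply connected cube complex \cite[Ch.~II.12]{BH}. The group $G$ acts on it properly and cocompactly, and stabilizers of cubes fix them pointwise.

The link of every vertex is the coset complex of $Q$. By Corollary \ref{c2} and Gromov's two link criteria, $\wt Y$ is CAT(0) and also carries an invariant CAT($-1$) metric; see \cite{Gro} and \cite[Appendix~I]{Dav}. So $G$ is hyperbolic. Every facet lies in exactly two $N$-cubes, so $H^N_c(\wt Y;\Z/2)\neq0$. As $N\geq2$, the group $G$ is not elementary. A finite subgroup of $G$ fixes a point of $\wt Y$ and is conjugate into some $G_c$, so $\nu$ is injective on it.

The actions of the vertex groups on $\CC$ agree on the groups $G_c$, and hence define an action of $G$. Fold $\R^N$ onto $\square$ by taking the distance to $2\Z$ in each coordinate. By Proposition \ref{p4}, two cubes of $\CC$ are in the same $G_c$-orbit exactly when their faces lying over $c$ coincide. Since $Y$ is connected, $G$ acts transitively on $\CC$.

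Let $\Gamma$ be the stabilizer of one cube. It has finite index in $G$, so it is admissible, and $\Gamma\backslash G=\CC$. The quotient $\wt Y/\Gamma$ is obtained from $\CC\times\square$ by identifying $(C,x)$ with $(Ch,x)$ for $h\in G_{c(x)}$. By the description of the orbits, this space is $Y$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Take $\Gamma$ and $\wt Y$ from Technical lemma \ref{tA}, and identify $K$ with $Y=\wt Y/\Gamma$. Choose $a$ so that Proposition \ref{p2} holds and $2r>k+1$. In low degrees the cohomology of $\Omega$ is then generated by the odd components of the Chern character of $E$. Passing to a frame bundle would kill these classes, but would create new ones corresponding to the even components. We compensate with an auxiliary variety that supplies exactly the even components. It is an instance of the approximation of classifying spaces by projective varieties due to Serre and Totaro \cite{Tot}.

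\begin{lemma}\label{l1}
There is a simply connected smooth projective variety $B$, with a holomorphic vector bundle $E'$ of even rank $2m$ and a holomorphic line bundle $L$, having the following properties. In degrees at most $k+1$, the algebra $H^*(B;\Q)$ is polynomial on $h=c_1(L)$ and the classes $\ch_j(E')$ with $j>0$ even. For odd $j$, the class $\ch_j(E')$ is divisible by $h$.
\end{lemma}

\begin{proof}
Take $m>k$ and $M\gg m$. Let $U\subset\PP(\Lambda^2\C^{M*})$ be the smooth variety of skew forms of rank exactly $2m$, up to scale. It is the quotient of the space of surjections $\C^M\to\C^{2m}$ by the free action of the group $GSp(2m,\C)$ of symplectic similitudes. The space of surjections is highly connected, and hence so is the classifying map $U\to BGSp(2m,\C)$.

Let $E'$ and $L$ be associated with the standard representation and the similitude character. The Chern roots of $E'$ are $h/2\pm t_1,\dots,h/2\pm t_m$. The rational cohomology of the classifying space is the algebra of polynomials in $h$ and the symmetric functions of the $t_i^2$. So $U$ has the stated properties, except for compactness.

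The boundary $\overline U\setminus U$ consists of forms of smaller rank and has codimension $2M-4m+1$ in $\overline U$. For large $M$, a general linear section $B$ of $\overline U$ of dimension $k+2$ misses it and is smooth. The Lefschetz theorem for smooth quasi-projective varieties \cite[Part~II, \S1.2]{GM} shows that $B\subset U$ is $(k+2)$-connected.
\end{proof}

On $\Omega\times B$, let $P$ be the holomorphic principal bundle of frames of $E\oplus E'$ and of $L$. Its structure group is
\[
H_\C=GL(r+2m,\C)\times\C^*,
\]
with maximal compact subgroup $H=U(r+2m)\times U(1)$.

\begin{lemma}\label{l2}
The reduced homology $\wt H_j(P;\Q)$ vanishes for $j\leq k$.
\end{lemma}

\begin{proof}
The algebra $H^*(BH;\Q)$ is polynomial on the universal classes $\ch_j$, $1\leq j\leq r+2m$, and one further class of degree two. The classifying map $\Omega\times B\to BH$ pulls these back to $\ch_j(E)+\ch_j(E')$ and $h$. For even $j$ the former class is $\ch_j(E')$. For odd $j$ it is congruent to $\ch_j(E)$ modulo $h$.

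By Proposition \ref{p2}, the property recalled in \S2.1 and Lemma \ref{l1}, these classes are polynomial generators of $H^*(\Omega\times B;\Q)$ in degrees at most $k+1$. So the classifying map is a rational homology isomorphism in those degrees. Its homotopy fibre is $P$, and $BH$ is simply connected. The Serre spectral sequence gives the result.
\end{proof}

The fibres of $P$ are not compact. We correct this by the construction of Samelson \cite{Sam}. The rank $r+2m+1$ of $H$ is even. Hence the complexified Cartan subalgebra has a complex subspace $\mathfrak a$ with $\mathfrak t_\C=\mathfrak t\oplus\mathfrak a$ over $\R$. Let $S$ be the product of $\exp\mathfrak a$ with the group of upper triangular unipotent matrices. It is a closed complex subgroup of $H_\C$, contractible and torsion-free. By the Iwasawa decomposition, multiplication $H\times S\to H_\C$ is a diffeomorphism. Therefore
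\[
\wh\Omega=P/S
\]
is a complex manifold homotopy equivalent to $P$, and $\wh\Omega\to\Omega$ is a proper holomorphic submersion.

The group $\Gamma$ acts on $\Omega$ and on its tautological bundle, and we let it act trivially on $B$, $E'$ and $L$. It then acts holomorphically on $\wh\Omega$, properly and cocompactly.

This action is free. An element $\gamma$ with a fixed point has finite order. It acts on the corresponding fibre of $E\oplus E'$ and of $L$ by an element conjugate into $S$, and hence trivially. It also acts trivially on $\WW/E\cong E^*$. Thus $\rho(\gamma)$ is unipotent of finite order, so $\rho(\gamma)=1$ and $\gamma=1$. Consequently
\[
X=\wh\Omega/\Gamma
\]
is a compact connected complex manifold.

Each finite subgroup of $\Gamma$ has a nonempty convex fixed set in $\wt Y$. So there is an equivariant map $u:\Omega\to\wt Y$. Its composite with $\wh\Omega\to\Omega$ induces the map $f:X\to Y$.

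Regard a local system $\LL$ on $Y$ as a $\Q\Gamma$-module through $\Gamma\to\pi_1(Y)$. The homology groups of $X$ and $Y$ with these coefficients are computed by tensoring the rational cellular chain complexes of $\wh\Omega$ and $\wt Y$ with $\LL$ over $\Q\Gamma$. Both complexes consist of projective $\Q\Gamma$-modules, because stabilizers are finite. The second is a resolution of $\Q$. By Lemma \ref{l2}, the first is exact, after augmentation, in degrees at most $k$. The comparison theorem for projective resolutions shows that $f_*$ is an isomorphism in degrees at most $k$.

Finally, multiplying $X$ by a Calabi--Eckmann manifold $S^{2p+1}\times S^{2q+1}$ with $p,q\geq k$ gives every sufficiently large dimension. This proves Theorem \ref{t1}.\qed

\section{Prescribed fundamental group}

The manifold of Theorem \ref{t1} has a large fundamental group, since it surjects onto $\Gamma$. To control the fundamental group we resolve the twistor space itself. Write $A(\,\cdot\,)$ for Sullivan's algebra of rational polynomial forms \cite{Sul}.

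\begin{theorem}\label{t2}
Let $K$ be a finite connected CW complex. There are a compact connected complex manifold $X'$ and a continuous map $f':X'\to K$ such that:
\begin{enumerate}
\item[a)] $f'$ induces an isomorphism $\pi_1(X')\to\pi_1(K)$;
\item[b)] $f'^*:A(K)\to A(X')$ has a left inverse in the homotopy category of commutative differential graded algebras.
\end{enumerate}
In particular $f'$ is surjective on rational homology. If $K$ is simply connected, then so is $X'$, and the rationalization $K_\Q$ is a homotopy retract of $X'_\Q$.
\end{theorem}

We keep the notation of the preceding sections. The proof uses the following description of fixed points.

\begin{technical}\label{tB}
Let $\gamma\in\Gamma$ be a nontrivial element of finite order. Its fixed set in $\Omega$ is nonempty and has codimension at least $a$.
\end{technical}

\begin{proof}
The homomorphism $\nu$ is injective on $\langle\gamma\rangle$ and $a\geq\dim W$. So there is a $\gamma$-equivariant injection $\iota:W\to R$. Using an invariant complement of its image, choose an equivariant map $\jmath:W\to R^*$ with $\jmath(w)(\iota w')=-b(w,w')$. The map $\phi=(\iota,\jmath):W\to R\oplus R^*$ is injective and satisfies
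\[
\langle\phi w,\phi w'\rangle=-b(w,w').
\]
Its graph is therefore an invariant maximal isotropic subspace of the nondegenerate space $W\oplus\phi(W)$.

The orthogonal complement $W''$ of this space has positive even dimension, and $\gamma$ acts on it with determinant one. Having finite order, $\gamma$ lies in a maximal torus of $SO(W'')$. It therefore fixes a maximal isotropic subspace $E''$ in each of the two families. For one of these choices, $\operatorname{graph}(\phi)\oplus E''$ belongs to $\F$. It is fixed by $\gamma$ and meets $W$ only in zero, so it lies in $\Omega$.

Now let $E$ be any fixed point, and decompose it into eigenspaces $E_\lambda$. Since $\WW/E\cong E^*$, the dimension of $E_1$ is half that of the fixed subspace of $\WW$, and so it is at least $a$. Since $\rho(\gamma)\neq1$, some $E_\lambda$ with $\lambda\neq1$ is nonzero. The tangent space $\Lambda^2E^*$ contains $E_1^*\otimes E_\lambda^*$, on which $\gamma$ acts by a scalar different from $1$. This gives the bound on the codimension.
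\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Carry out the proof of Theorem \ref{t1} with $k\geq\dim K$ and $a>k+1$. Let $X'\to\ZZ(\Gamma)$ be a resolution of singularities that is an isomorphism over the smooth locus \cite{BMi}. Let $f'$ be its composite with the map $\ZZ(\Gamma)\to Y$ induced by $u$.

\emph{The fundamental group.} By Armstrong's theorem \cite{Arm}, if a group acts properly discontinuously on a simply connected, locally compact metric space, the fundamental group of the quotient is the quotient of the group by the subgroup generated by the elements that have a fixed point. The identification is natural for equivariant maps.

Both $\Omega$ and $\wt Y$ are simply connected. In both, the elements with a fixed point are exactly those of finite order. For $\Omega$ this is Technical lemma \ref{tB}. Hence $\pi_1(\ZZ(\Gamma))\to\pi_1(Y)$ is an isomorphism. Resolving quotient singularities does not change the fundamental group \cite[Theorem~7.8]{Kol}. This proves a).

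\emph{The splitting.} Let $\Omega^\circ\subset\Omega$ be the set of points with trivial stabilizer. By Technical lemma \ref{tB} and properness, its complement is a closed analytic subset of codimension at least $a$. Let $X^\circ\subset X$ be the preimage of $\Omega^\circ/\Gamma$. As $\wh\Omega\to\Omega$ is a submersion, $X\setminus X^\circ$ also has codimension at least $a$. So $X^\circ\subset X$ is $(k+1)$-connected.

The quotient $\Omega^\circ/\Gamma$ is smooth, and is therefore an open subset of $X'$. We obtain maps
\[
X^\circ\longrightarrow X'\xrightarrow{\ f'\ }Y
\]
whose composite is the restriction of $f$. By Theorem \ref{t1}, this composite is an isomorphism on rational cohomology in degrees at most $k$.

Let $\mathcal M$ be a minimal model of $A(X^\circ)$, so that $\mathcal M^0=\Q$. Let $\mathcal I$ be the sum of $\mathcal M^{>k}$ and a complement of the cocycles in $\mathcal M^k$. It is a differential ideal. The quotient $\mathcal M/\mathcal I$ has the cohomology of $X^\circ$ in degrees at most $k$, and none in higher degrees. Since $k\geq\dim K$, the composite
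\[
A(Y)\longrightarrow A(X')\longrightarrow A(X^\circ)\simeq\mathcal M\longrightarrow\mathcal M/\mathcal I
\]
is an isomorphism in the homotopy category. This proves b). The assertion for simply connected $K$ follows from Sullivan's correspondence between rational spaces and their models \cite{Sul}.
\end{proof}

\begin{remark}
Theorem \ref{t2} fails for Kähler manifolds in two different ways. If $K$ has a nonzero rational triple Massey product, then so does $X'$, which is impossible for a Kähler manifold \cite{DGMS}. If $K$ is a closed oriented real hyperbolic manifold of dimension at least three, then $f'$ is onto in top rational homology, whereas every map from a compact Kähler manifold to $K$ is zero in that degree \cite{CT}.
\end{remark}

\section{Structures with type change}

A complex manifold is a generalized complex manifold of maximal type. Theorems \ref{t1} and \ref{t2} thus apply to generalized complex manifolds as they stand. The second also holds for structures that are symplectic on a dense open set.

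\begin{theorem}\label{t3}
For every finite connected CW complex $K$ there is a compact generalized complex manifold $M$, with a map $M\to K$ satisfying a) and b) of Theorem \ref{t2}, whose structure has type zero outside a nonempty submanifold of real codimension two and maximal type along it.
\end{theorem}

\begin{proof}
Let $M=\PP(T^*X'\oplus\mathcal O)$ be the fibrewise projective completion of the holomorphic cotangent bundle of $X'$. In local coordinates the canonical Poisson structure of $T^*X'$ is
\[
\sigma=\sum_i\frac{\partial}{\partial p_i}\wedge\frac{\partial}{\partial z_i}.
\]
The fibre translations $\partial/\partial p_i$ extend to the projective completion and vanish on the divisor at infinity. So $\sigma$ extends to a holomorphic Poisson structure on $M$, nondegenerate off that divisor and zero along it.

A holomorphic Poisson structure defines a generalized complex structure whose type is its corank \cite{Gua}. The projection $M\to X'$ has simply connected fibres and admits the zero section. Its composite with $f'$ therefore inherits a) and b).
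\end{proof}

\begin{thebibliography}{99}

\bibitem{Arm} M.\,A. Armstrong. \emph{The fundamental group of the orbit space of a discontinuous group.} Proc. Cambridge Philos. Soc. \textbf{64} (1968).

\bibitem{AHS} M.\,F. Atiyah, N.\,J. Hitchin, I.\,M. Singer. \emph{Self-duality in four-dimensional Riemannian geometry.} Proc. Roy. Soc. London Ser. A \textbf{362} (1978).

\bibitem{BMi} E. Bierstone, P. Milman. \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant.} Invent. Math. \textbf{128} (1997).

\bibitem{BPS} J. Bochi, R. Potrie, A. Sambarino. \emph{Anosov representations and dominated splittings.} J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{BM} F. Bosio, L. Meersseman. \emph{Real quadrics in $\C^n$, complex manifolds and convex polytopes.} Acta Math. \textbf{197} (2006).

\bibitem{BH} M. Bridson, A. Haefliger. \emph{Metric spaces of non-positive curvature.} Springer (1999).

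\bibitem{CT} J. Carlson, D. Toledo. \emph{Harmonic mappings of Kähler manifolds to locally symmetric spaces.} Publ. Math. IHÉS \textbf{69} (1989).

\bibitem{CW} G.\,R. Cavalcanti, B. Wensink. \emph{Symplectizing stable generalized complex four-manifolds.} arXiv:2611.29572 (2026).

\bibitem{DM} J. Davidov, O. Mushkarov. \emph{Twistor spaces of generalized complex structures.} J. Geom. Phys. \textbf{56} (2006).

\bibitem{Dav} M.\,W. Davis. \emph{The geometry and topology of Coxeter groups.} Princeton University Press (2008).

\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan. \emph{Real homotopy theory of Kähler manifolds.} Invent. Math. \textbf{29} (1975).

\bibitem{Des} G. Deschamps. \emph{Espace de twisteurs des structures complexes généralisées.} Math. Z. \textbf{279} (2015).

\bibitem{DFWZ} S. Douba, B. Fléchelles, T. Weisman, F. Zhu. \emph{Cubulated hyperbolic groups admit Anosov representations.} Geom. Topol. (2025); arXiv:2309.03695.

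\bibitem{DS} D. Dumas, A. Sanders. \emph{Geometry of compact complex manifolds associated to generalized quasi-Fuchsian representations.} Geom. Topol. \textbf{24} (2020).

\bibitem{FP} J. Fine, D. Panov. \emph{Symplectic domination.} Bull. London Math. Soc. \textbf{53} (2021).

\bibitem{GTY1} M. Gao, Z. Tang, W. Yan. \emph{A complex structure on $T^2\times S^4$: the genus-one case of Calabi's problem.} arXiv:2610.06067 (2026).

\bibitem{GTY2} M. Gao, Z. Tang, W. Yan. \emph{Complex structures on products with $S^4$.} arXiv:2611.29987 (2026).

\bibitem{GM} M. Goresky, R. MacPherson. \emph{Stratified Morse theory.} Springer (1988).

\bibitem{Gro} M. Gromov. \emph{Hyperbolic groups.} Essays in group theory, Springer (1987).

\bibitem{Gua} M. Gualtieri. \emph{Generalized complex geometry.} Ann. of Math. \textbf{174} (2011).

\bibitem{GW} O. Guichard, A. Wienhard. \emph{Anosov representations: domains of discontinuity and applications.} Invent. Math. \textbf{190} (2012).

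\bibitem{Hit} N.\,J. Hitchin. \emph{Generalized Calabi--Yau manifolds.} Q. J. Math. \textbf{54} (2003).

\bibitem{JS} T. Januszkiewicz, J. Świątkowski. \emph{Simplicial nonpositive curvature.} Publ. Math. IHÉS \textbf{104} (2006).

\bibitem{KT} D. Kan, W. Thurston. \emph{Every connected space has the homology of a $K(\pi,1)$.} Topology \textbf{15} (1976).

\bibitem{KLP} M. Kapovich, B. Leeb, J. Porti. \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings.} Geom. Topol. \textbf{22} (2018).

\bibitem{Kol} J. Kollár. \emph{Shafarevich maps and plurigenera of algebraic varieties.} Invent. Math. \textbf{113} (1993).

\bibitem{LN} I. Leary, B. Nucinkis. \emph{Every CW-complex is a classifying space for proper bundles.} Topology \textbf{40} (2001).

\bibitem{Ott} M. Otto. \emph{Highly acyclic groups, hypergraph covers, and the guarded fragment.} J. ACM \textbf{59} (2012).

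\bibitem{PP} D. Panov, A. Petrunin. \emph{Telescopic actions.} Geom. Funct. Anal. \textbf{22} (2012).

\bibitem{Sam} H. Samelson. \emph{A class of complex-analytic manifolds.} Portugal. Math. \textbf{12} (1953).

\bibitem{Sul} D. Sullivan. \emph{Infinitesimal computations in topology.} Publ. Math. IHÉS \textbf{47} (1977).

\bibitem{Tau} C.\,H. Taubes. \emph{The existence of anti-self-dual conformal structures.} J. Differential Geom. \textbf{36} (1992).

\bibitem{Tot} B. Totaro. \emph{Torsion algebraic cycles and complex cobordism.} J. Amer. Math. Soc. \textbf{10} (1997).

\end{thebibliography}
\end{document}
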